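\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}{Claim}[theorem]
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{conjecture}{Conjecture}
\numberwithin{equation}{section}

\newcommand{\ind}[1]{\mathrel{\mathop{\vcenter{\hbox{\oalign{\noalign{\kern-.3ex}\hfil$\vert$\hfil\cr\noalign{\kern-.7ex}$\smile$\cr\noalign{\kern-.3ex}}}}}\displaylimits_{#1}}}
\newcommand{\TV}{\subseteq_{\mathrm{TV}}}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Arc}{Arc}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\acl}{acl}
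\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Cb}{Cb}

\begin{document}
\title[An induced basis for stable graphs]{An Induced Basis for Stable Graphs With Large Chromatic Number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every infinite cardinal $\mu$ we give an explicit countable list of products of shift graphs such that a stable graph has chromatic number greater than $\mu$ if and only if it has an induced subgraph from the list. In particular, a stable graph of uncountable chromatic number contains an induced copy of the whole of $\Sh_n(\omega_1)$ for some $n$. This strengthens a theorem of Halevi, Kaplan and Shelah and answers two of their questions. Products are unavoidable, and the validity of the theorem for definable graphs characterizes stability.
\end{abstract}

\maketitle

\section{Introduction}
Write $\chi(G)$ for the least number of independent sets that cover a graph $G$. A basic problem in infinite graph theory is to find subgraphs that account for a large value of $\chi(G)$. The standard candidates are the shift graphs of Erd\H{o}s and Hajnal \cite{EH}. Let $[\lambda]^k$ be the set of increasing $k$-tuples from $\lambda$. For $u,v\in[\lambda]^k$ write $u\to^+v$, and also $v\to^-u$, if $u\neq v$ and $u(i+1)=v(i)$ for all $i<k-1$. The \emph{shift graph} $\Sh_k(\lambda)$ is the graph on $[\lambda]^k$ with these edges. The following was suggested in \cite{EHS,Taylor}.

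\begin{conjecture}[Strong Taylor's Conjecture]
If $\chi(G)$ is uncountable then, for some $n$, every finite subgraph of $\Sh_n(\omega)$ embeds in $G$.
\end{conjecture}

Hajnal and Komj\'ath \cite{HK} gave a counterexample. Halevi, Kaplan and Shelah studied the conjecture for \emph{stable} graphs, those with a stable first order theory. In \cite{HKS1} they proved it for $\omega$-stable graphs, and obtained its conclusion for superstable graphs with $\chi(G)>2^{\aleph_0}$. The main theorem of \cite{HKS2} gives the conclusion for all stable graphs with $\chi(G)>\beth_2(\aleph_0)$.

These results produce finite subgraphs, which cannot witness that $\chi(G)$ is uncountable. A witness inside $G$ was found in one case: if the edge relation is stable and $|G|=\chi(G)=\mu^+$, then $G$ has a clique of size $\mu^+$ \cite{HKS3}. We find witnesses in all stable graphs.

\begin{definition}\label{D:product}
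Let $\mu$ be an infinite cardinal, $S$ a nonempty finite set of positive integers, and $\Sigma\subseteq\{+,-\}^S$ a set that contains the constant function $+$ and is closed under reversing all signs. The associated \emph{$\mu$-shift product} has vertex set
\[V_S=\prod_{k\in S}[\lambda_k]^k,\qquad\text{where }\lambda_k=\beth_{k-1}(\mu)^+.\]
Vertices $u,v$ are adjacent if there is $\varepsilon\in\Sigma$ with $u_k\to^{\varepsilon(k)}v_k$ for all $k\in S$.
\end{definition}

For each $\mu$ there are countably many of these graphs. The choice $S=\{n\}$ gives $\Sh_n(\beth_{n-1}(\mu)^+)$.

\begin{theorem*}[Theorem \ref{T:main}]
Let $G$ be a stable graph and $\mu$ an infinite cardinal. Then $\chi(G)>\mu$ if and only if $G$ contains an induced copy of a $\mu$-shift product.
\end{theorem*}

It follows that a stable graph with $\chi(G)>\mu$ contains an induced $\Sh_n(\mu^+)$, and that one can take $n\leq k$ if $|G|\leq\beth_k(\mu)$ (Corollary \ref{C:main}). So the threshold $\beth_2(\aleph_0)$ of \cite{HKS2} drops to $\aleph_0$, as asked in the introduction of \cite{HKS1}, and the finite subgraphs are replaced by an uncountable induced one. The bound on $n$ answers \cite[Question 1.1]{HKS3}. The hypothesis cannot be weakened to $\chi(G)\geq\aleph_0$, as a disjoint union of finite cliques shows. Single shift graphs do not suffice as witnesses, even in $\omega$-stable graphs (Example \ref{E:products}). Finally, stability is exactly the right assumption.

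\begin{theorem*}[Theorem \ref{T:converse}]
Let $\mu$ be infinite. A complete theory of cardinality at most $2^\mu$ is stable if and only if every graph of chromatic number greater than $\mu$ definable in one of its models contains an induced $\mu$-shift product.
\end{theorem*}

The proof in \cite{HKS2} passes to a saturated extension of $G$, and so loses track of which types $G$ realizes. We record this information through \emph{large} types, whose local parts have long Morley sequences in $G$ itself. The aim is to express the vertices of a shift product as Skolem terms in such sequences, in a way that works for every choice of Skolem functions.

Several ingredients come from earlier work. The closed sets of Section \ref{S:towers} refine those of \cite[Section 3]{HKS3}. Splitting a pattern of equalities into orbits, and excluding long orbits by a free $\mathbb Z$-action, are ideas from \cite{HKS1}. We also use arc digraphs \cite{EH,PR}, Lachlan's locally isolated types \cite{Lachlan}, and the Tarski--Vaught property of Shelah's stable systems \cite[Section XII.2]{Shelah}.

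Section \ref{S:large} develops large types. In Section \ref{S:towers} we use the chromatic number to build a finite tower of models with large types, and in Section \ref{S:terms} we convert the tower into a Skolem term. Section \ref{S:canonical} removes unwanted edges. The theorems above are proved in Section \ref{S:conclusion}.

\section{Preliminaries}
Tuples are finite unless stated otherwise, $a\in A$ may mean that $a$ is a tuple from $A$, and $AB$ stands for $A\cup B$.

\subsection{Stability}
Until the end of Section \ref{S:canonical}, $T=T^{eq}$ is a complete stable theory in a countable language $\mathcal L$, with monster model $\mathbb U$. We use forking calculus freely; see \cite{Shelah} or \cite[Chapter 1]{Pillay}. In particular, types over algebraically closed sets are stationary and definable, and over a model nonforking is the same as finite satisfiability. The \emph{product} of a family of types over a model is the type of an independent family of realizations.

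A \emph{local type} $\tp_\varphi(a/A)$ records the truth values of $\varphi(a,b)$ for $b\in A$. By the usual coding, finitely many formulas $\varphi$ can be treated as one. For every $\varphi(x,y)$ there is a formula $\delta_\varphi(y,z)$ with the following property. If $A=\acl(A)$ and $p=\tp(a/A)$, then the $\varphi$-definition $d_p\varphi(y)$ of the global nonforking extension of $p$ is $\delta_\varphi(y,c)$ for a unique element $c$. This element lies in $A$ and is denoted $\Cb_\varphi(a/A)$.

\begin{fact}\label{F:cb}
If $A\subseteq B$ are algebraically closed and $\Cb_\varphi(a/B)\in A$, then $\Cb_\varphi(a/A)=\Cb_\varphi(a/B)$.
\end{fact}

The type $\tp(b/A)$ is \emph{locally isolated} if each $\tp_\varphi(b/A)$ follows from a single formula of $\tp(b/A)$. A set is \emph{locally atomic} over $A$ if all its tuples have locally isolated types over $A$. We say that $B$ is \emph{dominated by $A$ over $N$} if $e\ind{N}A$ implies $e\ind{N}AB$ for all $e$. We write $A\TV B$ if $A\subseteq B$ and every formula over $A$ with a solution in $B$ has one in $A$. This relation is transitive. By finite satisfiability, $A\TV AB$ whenever $B\ind{N}A$ for some model $N\subseteq A$.

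\begin{fact}\label{F:models}
\begin{enumerate}
\item \cite{Lachlan}, \cite[Chapter IV]{Shelah} Every consistent formula over $A$ belongs to a locally isolated complete type over $A$. Every $\aleph_1$-saturated model containing $A$ has an elementary submodel that contains $A$ and is locally atomic over $A$.
\item \cite[Chapters IV and V]{Shelah} If $K$ is an $\aleph_1$-saturated model and $A$ is any set, then some $\aleph_1$-saturated model containing $KA$ is dominated by $A$ over $K$ (namely, the $\aleph_1$-prime model).
\end{enumerate}
\end{fact}

The next lemma is also standard.

\begin{lemma}\label{L:isolation}
Let $N$ be a model.
\begin{enumerate}
\item If $A\TV B$, a locally isolated type over $A$ has a unique extension to $B$, and the same formulas locally isolate it.
\item If $\tp(b/NA)$ is locally isolated, then $b$ is dominated by $A$ over $N$.
\item Suppose that $b$ is dominated by $A$ over $N$. For every $a\in A$ and every $\varphi$ there is $\theta(x)\in\tp(b/NA)$ all of whose solutions $b'$ satisfy $\tp_\varphi(b'a/N)=\tp_\varphi(ba/N)$. In particular, if $A$ is countable then $\tp(b/NA)$ follows from countably many of its formulas.
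\end{enumerate}
\end{lemma}
\begin{proof}
(1) If $\theta$ isolates the $\varphi$-type, the formula in $y$ saying that $\theta(x)$ does not decide $\varphi(x,y)$ has no solution in $A$, hence none in $B$. (2) If $e\ind{N}A$ then $NA\TV NAe$, so $b\ind{NA}e$ by (1). (3) By definability of types, the condition $y\ind{N}A$ is a partial type in $y$, and every tuple from $N$ satisfies it. Together with $\tp(b/NA)$ it implies $\varphi(x,a,y)\leftrightarrow d_{\tp(ba/N)}\varphi(y)$. Apply compactness.
\end{proof}

\subsection{Graph theory}
The chromatic number and the components of a loopless digraph are those of the underlying graph. Chromatic number does not decrease along homomorphisms. We use the following observations, for infinite $\mu$, without further comment.
\begin{itemize}
\item If $\chi(X)>\mu$, the same holds for some component of $X$, for some part of any partition of the vertices into $\mu$ sets, and for some part of any finite partition of the arcs.
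\item If $\chi(X)>2^\mu$, the same holds for some part of any partition of the arcs into $\mu$ sets. (Take the product coloring.)
\end{itemize}
The vertices of the \emph{arc digraph} $\Arc(X)$ are the arcs of $X$, and its arcs lead from $(x,y)$ to $(y,z)$.

\begin{fact}[see \cite{EH,PR}]\label{F:arc}
For a loopless digraph $X$ and infinite $\mu$, $\chi(\Arc(X))\leq\mu$ if and only if $\chi(X)\leq2^\mu$. Hence, for a cardinal $\lambda$, $\chi(\Sh_n(\lambda))\leq\mu$ if and only if $\lambda\leq\beth_{n-1}(\mu)$.
\end{fact}
\begin{proof}
Given a coloring of $\Arc(X)$, color a vertex of $X$ by the set of colors of the arcs leaving it. Given a coloring $f\colon X\to\{0,1\}^\mu$, color $(x,y)$ by $(\xi,f(x)(\xi))$, where $\xi$ is the first place at which $f(x)$ and $f(y)$ differ. The last assertion follows by induction on $n$.
\end{proof}

Products of graphs and digraphs are categorical: adjacency is required in every coordinate. Put
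\[X_1(\mu)=(\mu^+,<),\qquad X_{n+1}(\mu)=(\mu^+,<)\times\Arc(X_n(2^\mu)).\]

\begin{lemma}\label{L:easy}
We have $\chi(X_n(\mu))>\mu$, and $X_n(\mu)$ maps homomorphically to every $\mu$-shift product with $\max S\leq n$. So every $\mu$-shift product has chromatic number greater than $\mu$.
\end{lemma}
\begin{proof}
The first assertion is clear for $n=1$. Given a map $X_{n+1}(\mu)\to\mu$, assign to each vertex $x$ of $\Arc(X_n(2^\mu))$ a value taken unboundedly often on $\mu^+\times\{x\}$. By induction and Fact \ref{F:arc}, two adjacent vertices get the same value, and this yields a monochromatic arc of $X_{n+1}(\mu)$. Since $\Arc$ commutes with products, $X_n(\mu)$ is a digraph on $V_{\{1,\dots,n\}}$ whose arcs satisfy $\to^+$ in every coordinate. Project it to $V_S$.
\end{proof}

\section{Domination and large types}\label{S:large}
Our first tool says that every extension of a type becomes a dominated extension once we add independent copies of it.

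\begin{proposition}\label{P:domination}
Let $K$ be an $\aleph_1$-saturated model and $a,c$ countable tuples. There is an at most countable Morley sequence $I$ in $\tp(ac/K)$ such that $I\ind{K}c$ and $a$ is dominated by $cI$ over $K$.
\end{proposition}
\begin{proof}
Put $b=ac$, choose a countable $N_0\prec K$ with $b\ind{N_0}K$, and let $q$ be the global nonforking extension of $\tp(b/K)$. Consider pairs $(N,I)$ where $N\succ N_0$ is a countable model with $N\ind{N_0}b$, and $I$ is an at most countable family of independent realizations of $q|Nc$. Order them by inclusion. They are closed under unions of countable chains. By local character, $b$ has no forking chain of length $\omega_1$, so there is a pair $(N,I)$ with
\begin{equation}\label{e:max}
b\ind{NcI}N'I'\quad\text{for every larger pair }(N',I').
\end{equation}
Let $e\ind{N}cI$. We show that $e\ind{N}bI$.

Suppose first that $b$ forks with $e$ over $N$. Let $b_1,b_2,\dots$ be a Morley sequence over $NebI$ in the nonforking extension of $\tp(b/\acl(Ne))$. The canonical base of this type is definable over the sequence, so $b$ forks with $b_1\dots b_r$ over $N$ for some least $r$. By total indiscernibility and the minimality of $r$, the tuples $b_1,\dots,b_r$ are independent over $N$. Also $b_1\dots b_r\ind{N}cI$, because $e\ind{N}cI$. Adding them to $I$ therefore gives a larger pair. Now \eqref{e:max} and transitivity give $b_1\dots b_r\ind{N}b$, a contradiction.

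So $e\ind{N}b$. Take a countable model $N'\supseteq Ne$ with $N'\ind{Ne}bI$. Then $N'\ind{N}b$ and $N'\ind{N}cI$, so $(N',I)$ is a larger pair. By \eqref{e:max}, $e\ind{N}bI$.

By saturation and stationarity, an automorphism over $N_0b$ moves $N$ into $K$. Moving $I$ over $Nb$, we may also assume that $bI\ind{N}K$. If now $e\ind{K}cI$, then $Ke\ind{N}cI$, hence $Ke\ind{N}bI$, and so $e\ind{K}bI$.
\end{proof}

Fix a model $M$ and a nonprincipal ultrafilter $\mathcal D$ on $\omega$. A star denotes the ultrapower by $\mathcal D$, and we regard $M^*$ as a submodel of $\mathbb U$.

\begin{definition}
Let $\nu$ be infinite. A type $p$ over some $N\prec M$, in any number of variables, is \emph{$\nu$-large} if for every $\varphi(x,y)$ and every $A\subseteq M$ with $|A|\leq\nu$ there is $b\in M$ such that
\[\varphi(b,a)\leftrightarrow d_p\varphi(a)\quad\text{for all }a\in A.\]
A type over some $N\prec M^*$ is \emph{internally $\nu$-large} if the same holds with $b\in M^*$ for all sets $A=\prod_iA_i/\mathcal D$, where $A_i\subseteq M$ and $|A_i|\leq\nu$.
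\end{definition}

Both notions depend only on the definitions of the local parts of $p$. In particular, they are unaffected by nonforking extension.

\begin{lemma}\label{L:closure}
Let $N\prec M$. A product of $\nu$-large types over $N$ is $\nu$-large. If $\tp(C/N)$ is $\nu$-large and $b$ is dominated by $C$ over $N$, then $\tp(bC/N)$ is $\nu$-large. The same holds for internally large types over $N\prec M^*$.
\end{lemma}
\begin{proof}
Let $A$ be as in the definition. We may add to $A$ the finitely many parameters used below, and assume that it meets all relevant sorts. For products it is enough to treat two types $p(x),q(x')$. Given $\varphi(x,x',y)$, let $\psi(x',y)=d_p\varphi$. Apply the largeness of $q$ to $\psi$ and $A$ to get $b'$. Then apply the largeness of $p$ to $\varphi$ and $Ab'$.

For the second assertion, fix $\varphi(x,z,y)$ and $c\in C$. Enlarging $c$, let $\theta(x,c)$ be given by Lemma \ref{L:isolation}(3), where $\theta(x,z)$ is over $N$. Put $q=\tp(bc/N)$ and
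\[\eta(z,y)=\exists x\,\theta(x,z)\wedge\forall x\bigl(\theta(x,z)\to(\varphi(x,z,y)\leftrightarrow d_q\varphi(y))\bigr).\]
The $\eta$-definition of $\tp(c/N)$ is identically true. By largeness there is $c'\in M$ with $\eta(c',a)$ for all $a\in A$. Take $b'\in M$ with $\theta(b',c')$; then $b'c'$ is as required. The internal case has the same proof.
\end{proof}

We need two consequences of Proposition \ref{P:domination}. The first transfers a local type from one base tuple to another that agrees with it on a single formula.

\begin{lemma}\label{L:lifting}
Let $N\prec M$, let $q(x,y)=\tp(ac/N)$ be $\nu$-large, and let $\varphi(x,y;u)$ be a formula. There is a formula $\psi$ with the following property. If $\tp(B/N)$ is $\nu$-large, $c'\in B$ and $\tp_\psi(c'/N)=\tp_\psi(c/N)$, then there is $a'$ such that $\tp_\varphi(a'c'/N)=\tp_\varphi(ac/N)$ and $\tp(a'B/N)$ is $\nu$-large.
\end{lemma}
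\begin{proof}
Take an $\aleph_1$-saturated $K\succ N$ with $K\ind{N}ac$, and take $I$ from Proposition \ref{P:domination}. Lemma \ref{L:isolation}(3) gives a formula $\theta(x,c,g,k)$, with $g\in I$ and $k\in K$, that is satisfied by $a$ and determines $\tp_\varphi(xc/K)$. The type $r(z)=\tp(g/N)$ is $\nu$-large by Lemma \ref{L:closure}. Let $\psi(y;w,u)$ be the $r$-definition of
\[\eta(z;y,w,u)=\exists x\,\theta(x,y,z,w)\wedge\forall x\bigl(\theta(x,y,z,w)\to(\varphi(x,y,u)\leftrightarrow d_q\varphi(u))\bigr).\]
It is a formula over $N$; its parameters may be absorbed into the parameter variables. We have $\psi(c,k,u)$ for all $u\in K$. Since $\tp(c/K)$ is definable over $N\prec K$, there is $k'\in N$ such that $\psi(c,k',u)$ holds for all $u\in N$.

Given $B$ and $c'$, choose $g'\models r$ with $g'\ind{N}B$. Then $\eta(g',c',k',u)$ holds for all $u\in N$. Let $a'$ satisfy $\theta(x,c',g',k')$ and have a locally isolated type over $NBg'$. Then $a'c'$ has the required $\varphi$-type, and $\tp(a'Bg'/N)$ is $\nu$-large by Lemmas \ref{L:isolation}(2) and \ref{L:closure}.
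\end{proof}

The second consequence drives the induction in Section \ref{S:terms}.

\begin{lemma}\label{L:step}
Let $K\prec B^+$ be $\aleph_1$-saturated models, $B^-$ a set, $c\in B^-$, $b$ a tuple and $\varphi$ a formula. There are $D\supseteq B^+$, $I$ and $b'$ such that:
\begin{enumerate}
\item $D\ind{B^+}B^-$, $I\ind{K}B^-D$, and $I$ is a Morley sequence in the type over $K$ of a countable tuple from $bcB^+$;
\item $\tp(b'/B^-DI)$ is locally isolated and $\tp_\varphi(b'c/B^+)=\tp_\varphi(bc/B^+)$;
\item every local type over $K$ that is realized in $D$ is realized in $B^+$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a countable $N_0\prec B^+$ with $bc\ind{N_0}B^+$. By Fact \ref{F:models}, choose $N\prec B^+$ containing $KN_0$ and locally atomic over it, and then an $\aleph_1$-saturated $K'\succ N$ dominated by $N$ over $K$. We may assume that $K'\ind{N}B^+B^-$. Put $D=B^+K'$.

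For (3), let $d\in K'$ and $e\in B^+$, and let $\psi(d,e;y)$ be given. Since $e\ind{N}K'$, there is a formula $\psi'$ over $N$ with $\psi(d',e,k)\leftrightarrow\psi'(d',k)$ for all $d'\in K'$ and $k\in K$. By Lemma \ref{L:isolation}(3), some formula of $\tp(d/N)$ decides $\psi'(x,k)$ for all $k\in K$. Any solution $d'\in N$ of it satisfies $\tp_\psi(d'e/K)=\tp_\psi(de/K)$.

Apply Proposition \ref{P:domination} to $b$ and $cN_0$, obtaining $I_0$. Let $I$ realize $\tp(I_0/K)$ independently of $B^-D$ over $K$. Then (1) holds and $I\equiv_{KcN_0}I_0$. By Lemma \ref{L:isolation}(3), $\tp(b/KcN_0I_0)$ follows from countably many formulas. Its conjugate over $KcN_0I$ is therefore realized in an $\aleph_1$-saturated model dominated by $cI$ over $K'$. This gives $b_1\equiv_{KcN_0}b$ that is dominated by $cI$ over $K'$.

Our choices give $K'cI\ind{N}B^+$, so $K'b_1cI\ind{N}B^+$ by domination. Also $b_1c\ind{N_0}K$, and $N$ is dominated by $K$ over $N_0$ by Lemma \ref{L:isolation}(2), so $b_1c\ind{N_0}N$. Thus $b_1c\ind{N_0}B^+$, and $b_1c\equiv_{B^+}bc$ by stationarity.

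Next, $b_1$ is dominated by $K'cI$ over $B^+$. Indeed, if $e\ind{B^+}K'cI$, then $eB^+\ind{K'}cI$, hence $eB^+\ind{K'}b_1cI$, and so $e\ind{B^+}K'b_1cI$. By Lemma \ref{L:isolation}(3), some formula of $\tp(b_1/DcI)$ determines $\tp_\varphi(xc/B^+)$. Let $b'$ be a solution of it with a locally isolated type over $B^-DI$.
\end{proof}

\section{Towers from large chromatic number}\label{S:towers}
Until the end of Section \ref{S:canonical}, $\mu$ is an infinite cardinal, $G=(V,E)$ is a stable graph with $\chi(G)>\mu$, $M=G^{eq}$, $T=\mathrm{Th}(M)$ and $\delta=\delta_E$.

\subsection{Closed sets}
Fix a well-order $<$ of $M$. For $a\in M$ let $M_{<a}$ be the set of its predecessors, and choose a countable $P(a)\subseteq M_{<a}$ with $a\ind{P(a)}M_{<a}$. For $\nu\geq\mu$ and $c\in M$, choose $W_\nu(c)\subseteq M$ of size at most $\nu$ with the following property for every $\varphi$: if there is a subset of $M$ of size at most $\nu$ on which $\delta_\varphi(y,c)$ agrees with no $\varphi(b,y)$, $b\in M$, then $W_\nu(c)$ is such a set.

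Expand $M$ to a structure $M^+$ by $<$ and $\mu$ many functions, so that each substructure is an elementary submodel of $M$ and contains $P(a)\cup W_\mu(a)$ for each of its elements $a$. Call these substructures \emph{closed}, and write $\cl(A)$ for the one generated by $A$. Let $\cl_\nu(A)$ be the least closed superset of $A$ that is also closed under $W_\nu$. This operator is finitary, and $|\cl_\nu(A)|\leq\nu$ for finite $A$.

\begin{lemma}\label{L:closed}
\begin{enumerate}
\item If $A,B\subseteq M$ are closed under $P$, then $A\ind{A\cap B}B$.
\item If $N=\cl_\nu(N)$ and each local part of $p\in S(N)$ is realized in $M$, then $p$ is $\nu$-large. For $\nu=\mu$ this applies to all closed $N$.
\item If $R\subseteq C$ are closed and $C\cap\cl_\nu(R)=R$, then $\tp(C/R)$ is $\nu$-large.
\item If $\nu^\mu=\nu$ and $|\Lambda|\leq\mu$, there is a map $\rho_\nu\colon M^\Lambda\to\nu$ with the following property. If $\rho_\nu(f)=\rho_\nu(f')$ and $f,f'$ agree on $\Lambda_0\subseteq\Lambda$, then they agree at every $i$ with $f(i)\in\cl_\nu(f[\Lambda_0])$.
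\end{enumerate}
\end{lemma}
\begin{proof}
(1) As in \cite[Lemma 3.1]{HKS3}, we show that $A\cap J\ind{A\cap B\cap J}B\cap J$ by induction on initial segments $J$. Limit steps follow from finite character. If the next element $a$ lies, say, in $A$, then $a\ind{A\cap J}J$, so $a$ can be added on the left. If also $a\in B$, it can then be added to the base and on the right.

(2) We have $c=\Cb_\varphi(p)\in N$, so $W_\nu(c)\subseteq N$. A realization in $M$ of the $\varphi$-part of $p$ shows that $W_\nu(c)$ is not a counterexample to largeness, so there is none. (3) By (1), $C\ind{R}\cl_\nu(R)$. Apply (2).

(4) For each finite $F\subseteq M$ fix an injection $\iota_F\colon\cl_\nu(F)\to\nu$. Let $\rho_\nu(f)$ code the partial function $(s,i)\mapsto\iota_{f[s]}(f(i))$, where $s\subseteq\Lambda$ is finite and $i\in\Lambda$.
\end{proof}

The following finiteness is what allows us to start from $\chi(G)>\aleph_0$.

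\begin{lemma}\label{L:finite}
For all $a$ and $\varphi$, the set $\{\Cb_\varphi(a/C):C\text{ closed}\}$ is finite.
\end{lemma}
\begin{proof}
We prove the following by induction on initial segments $J$ of $M$: if $F\subseteq M$ is finite and $\Cb_\varphi(a/M)\in\acl(JF)$, then $\Cb_\varphi(a/C)$ takes finitely many values on closed sets $C\supseteq F$. The lemma is the case $J=M$, $F=\emptyset$.

For $J=\emptyset$ use Fact \ref{F:cb}. Limit steps are immediate. Consider the successor segment $Jb$. The sets $C$ containing $b$ are covered by the induction hypothesis for $J$ and $Fb$. For the others, let $a'$ and $a''$ realize the nonforking extensions to $M$ of $\tp(a/\acl(JFb))$ and $\tp(a/\acl(JF))$, respectively. By Fact \ref{F:cb}, $\tp_\varphi(a'/M)=\tp_\varphi(a/M)$. If $F\subseteq C$ and $b\notin C$, then $Jb\ind{C\cap J}C$ by Lemma \ref{L:closed}(1). Hence $b\ind{JF}C$, so $a'\ind{JF}C$ and $a'\equiv_Ca''$. Thus $\Cb_\varphi(a/C)=\Cb_\varphi(a''/C)$, and the induction hypothesis applies to $a''$.
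\end{proof}

Define a digraph $Y$ on $M$, possibly with loops, by letting $(c,c')$ be an arc if there is $a\in V$ with
\begin{equation}\label{e:Y}
\delta(a,c)\quad\text{and}\quad\Cb_E(a/\cl(c'))=c'.
\end{equation}

\begin{lemma}\label{L:Y}
Either $Y$ has a loop or $\chi(Y)>2^\mu$.
\end{lemma}
\begin{proof}
For $a\in V$ the family $\mathcal F(a)=\{\cl(\Cb_E(a/C)):C\text{ closed}\}$ is finite. Fix an edge $(a,b)$. Call a closed set $C$ \emph{good} if independent realizations of $\tp(a/C)$ and $\tp(b/C)$ are adjacent. This is equivalent both to $\delta(b,\Cb_E(a/C))$ and to $\delta(a,\Cb_E(b/C))$. The set $M$ is good. By Fact \ref{F:cb}, if $C$ is good then so are its subsets $\cl(\Cb_E(a/C))$ and $\cl(\Cb_E(b/C))$. So a minimal good member $C=C(a,b)$ of $\mathcal F(a)\cup\mathcal F(b)$ satisfies
\[C=\cl(\Cb_E(a/C))=\cl(\Cb_E(b/C))\in\mathcal F(a)\cap\mathcal F(b).\]

Enumerate each $\mathcal F(a)$. Partition the vertices by $|\mathcal F(a)|$, and then the ordered edges $(a,b)$ by the positions of $C(a,b)$ in the two enumerations. This gives a digraph $X\subseteq E$ with $\chi(X)>\mu$, and sets $C^\pm(a)\in\mathcal F(a)$ such that $C^+(a)=C(a,b)=C^-(b)$ on its arcs. Put $c^+(a)=\Cb_E(a/C^+(a))$. Fix an injection $\iota_C\colon C\to\mu$ for each closed $C$ of size at most $\mu$. After one more partition of the vertices, $\iota_{C^+(a)}(c^+(a))$ is constant.

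Now all in-neighbors $a$ of a vertex $b$ have the same value $c^+(a)$; call it $c^-(b)$. If $a$ is neither a source nor a sink, it witnesses that $(c^-(a),c^+(a))$ is an arc of $Y$. So after deleting two independent sets, $X$ maps homomorphically to $\Arc(Y)$. Apply Fact \ref{F:arc}.
\end{proof}

\subsection{Building a tower}
\begin{definition}
A \emph{tower} of height $n\geq1$ over a model $R$ consists of a set $B_0$, models $B_1,\dots,B_n$ with $B_0\supseteq B_1\supseteq\dots\supseteq B_n=R$, and an elementary map $\sigma\colon B_1\to B_0$ fixing $R$ pointwise, such that
\[\sigma B_{j+1}\subseteq B_j\quad\text{and}\quad B_j\ind{\sigma B_{j+1}}\sigma B_j\qquad(0<j<n).\]
\end{definition}

\begin{theorem}\label{T:tower}
There is a tower over some $R\prec M$ in which $\tp(B_j/R)$ is $\beth_j(\mu)$-large for all $j<n$, and there are $a\in B_0$ and $c\in B_1$ with
\begin{equation}\label{e:edge}
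\delta(a,c)\quad\text{and}\quad\Cb_E(a/\sigma B_1)=\sigma c.
\end{equation}
\end{theorem}
\begin{proof}
If $a$ witnesses a loop of $Y$ at $c$, take $n=1$, $R=\cl(c)$ and $B_0=Ra$, and use Lemma \ref{L:closed}(2). So assume that $Y$ is loopless and $\chi(Y)>2^\mu$.

Let $\varphi(x,y;u)$ code the two formulas $E(x,u)$ and $\delta(x,y)$. For each arc $(c,c')$ of $Y$ choose a witness $a$. The type $\tp(ac/\cl(c'))$ is $\mu$-large, so Lemma \ref{L:lifting} assigns to it and $\varphi$ a formula $\psi$. By Lemma \ref{L:closed}(1), $\Cb_\psi(c/\cl(c'))$ lies in $\cl(c)\cap\cl(c')$. So there are terms $s^\pm$ of $M^+$ with
\begin{equation}\label{e:psi}
\Cb_\psi(c/\cl(c'))=s^+(c)=s^-(c').
\end{equation}
Partition the arcs into $\mu$ classes according to $(s^+,s^-)$. Then partition the vertices into $2^\mu$ classes according to the type of $c$ in $M^+$ and the value of $\rho_{2^\mu}$ at the enumeration of $\cl(c)$ by terms. Passing to a component, we get a connected subdigraph $Y_1$ with $\chi(Y_1)>2^\mu$ on which all these data are constant.

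Fix an arc $(c_0,c_1)$ of $Y_1$ and put $C=\cl(c_0)$. For $c\in Y_1$ let $\jmath_c\colon C\to\cl(c)$ be the $M^+$-isomorphism sending $c_0$ to $c$. Put
\[R=\{x\in C:\jmath_c(x)=x\text{ for all }c\in Y_1\},\qquad D^\pm=\cl(R\cup\{s^\pm(c_0)\}).\]
The set $R$ is closed. For each arc $(c,c')$ of $Y_1$, \eqref{e:psi} shows that $\jmath_c^{-1}\jmath_{c'}$ restricts to an isomorphism $\tau\colon D^-\to D^+$ over $R$ sending $s^-(c_0)$ to $s^+(c_0)$. This description does not depend on the arc, so
\begin{equation}\label{e:tau}
\jmath_{c'}\restriction D^-=\jmath_c\circ\tau\quad\text{for every arc $(c,c')$ of }Y_1.
\end{equation}
Since $Y_1$ is connected, the set of fixed points of $\tau$ is exactly $R$. Since $\tau$ preserves $<$, it has no other periodic points.

Let $C_1=C$ and $C_{j+1}=\tau^{-1}[C_j]$, the domain of $\tau^j$. These closed sets decrease and contain $R$. For $j\geq2$ we have $C_j\cap\tau C_j=\tau C_{j+1}$, and hence
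\begin{equation}\label{e:lower}
C_j\ind{\tau C_{j+1}}\tau C_j.
\end{equation}

\begin{claim}
$C_n=R$ for some $n$.
\end{claim}
\begin{proof}
Otherwise, for each $k$ there is $x_k\in C\setminus R$ such that $\tau^ix_k$ is defined whenever $|i|\leq k$. For $c\in Y_1$ and $i\in\mathbb Z$, let $F_c(i)$ be the class of the sequence $(\jmath_c(\tau^ix_k))_{k\geq|i|}$ modulo eventual equality. Each $F_c$ is injective, and $F_{c'}(i)=F_c(i+1)$ on arcs by \eqref{e:tau}. Translation acts freely on injective functions with domain $\mathbb Z$. Coloring each orbit by parity gives $\chi(Y_1)\leq2$, a contradiction.
\end{proof}

Take the least such $n$. Since $c_0\notin R$, we have $n\geq2$.

\begin{claim}
For $1\leq j<n$, the type $\tp(C_j/R)$ is $\beth_j(\mu)$-large.
\end{claim}
\begin{proof}
For $j=1$, the constancy of $\rho_{2^\mu}$ gives $C\cap\cl_{2^\mu}(R)=R$, and Lemma \ref{L:closed}(3) applies.

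For $2\leq j<n$ let $Y_j$ be the following digraph. Its vertices are the $M^+$-embeddings $C_j\to M^+$ over $R$. Its arcs are the pairs $(f\restriction C_j,f\tau\restriction C_j)$, where $f$ is such an embedding of $C_{j-1}$. The two ends of an arc agree exactly on $R$, so there are no loops. Identifying $c\in Y_1$ with $\jmath_c$, the map $f\mapsto(f\restriction C_j,f\tau\restriction C_j)$ is a homomorphism $Y_{j-1}\to\Arc(Y_j)$; for $j=2$ this is \eqref{e:tau}. By Fact \ref{F:arc} and induction, $\chi(Y_j)>\nu$, where $\nu=\beth_j(\mu)$.

Hence some arc $(f,f')$ of $Y_j$ has $\rho_\nu(f)=\rho_\nu(f')$. Then $fC_j\cap\cl_\nu(R)=R$, so $\tp(C_j/R)=\tp(fC_j/R)$ is $\nu$-large.
\end{proof}

Let $C'=\cl(c_1)$, so that $D^+\subseteq C\cap C'$. Choose an $\mathcal L$-elementary map $h\colon C\to\mathbb U$ over $D^+$ with $hC\ind{D^+}C'$. Put $B_j=hC_j$ for $j\geq1$, $\sigma=\jmath_{c_1}h^{-1}$ and $c=hc_0$. Then $\sigma B_1=C'$, $\sigma B_2=D^+$ and $\sigma c=c_1$, and $\sigma=h\tau h^{-1}$ on $B_2$. The conditions in the definition of a tower follow from the choice of $h$ and from \eqref{e:lower}.

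It remains to define $B_0$. The type $\tp(B_1/C')$ is the nonforking extension of $\tp(C/D^+)$, so it is $\mu$-large. By \eqref{e:psi}, $\Cb_\psi(c_0/C')\in D^+$ for the formula $\psi$ attached to $(c_0,c_1)$. By Fact \ref{F:cb}, $\tp_\psi(c/C')=\tp_\psi(c_0/C')$. So Lemma \ref{L:lifting} and \eqref{e:Y} give $a$ such that \eqref{e:edge} holds and $\tp(aB_1/C')$ is $\mu$-large. Put $B_0=aB_1C'$. As $|C'|\leq\mu$, each local part of $\tp(aB_1/C')$ is realized in $M$. The same is then true of $\tp(B_0/R)$, which is therefore $\mu$-large by Lemma \ref{L:closed}(2).
\end{proof}

\section{From towers to Skolem terms}\label{S:terms}
Take the ultrapower of the tower of Theorem \ref{T:tower}, together with $M$, and embed it in $\mathbb U$. Put $K=R^*\prec M^*$. Independence over a model is finite satisfiability, so by \L o\'s's theorem we get a tower over $K$, and \eqref{e:edge} still holds. The models $B_1^*,\dots,B_n^*$ are $\aleph_1$-saturated. If $b=(b_i)/\mathcal D\in B_j^*$, then $\Cb_\varphi(b/K)=(\Cb_\varphi(b_i/R))/\mathcal D$. Choosing witnesses coordinatewise, we see that $\tp(B_j^*/K)$ is internally $\beth_j(\mu)$-large.

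Add to $\mathcal L(K)$ a tuple of function symbols $F_\theta$ for each $\mathcal L$-formula $\theta(x,y)$. Let $T^{sk}$ be the incomplete theory consisting of the elementary diagram of $K$ and the axioms $\forall y\,(\exists x\,\theta(x,y)\to\theta(F_\theta(y),y))$. From now on a \emph{term} is a finite tuple of terms of this language.

\begin{definition}
Suppose that each of certain disjoint tuples of variables is assigned a complete $\mathcal L$-type over $K$. A formula in these variables is \emph{forced} if it follows from $T^{sk}$ together with the product of the assigned types.
\end{definition}

Being forced is unaffected by dummy variables and by injective renamings that respect the assigned types. We use tuples of variables $z_{k,i}$, where $z_{k,i}$ is assigned a type $p_k$. For a term $t$, let $t^{[l]}$ be obtained by replacing each $z_{k,i}$ with $z_{k,i+l}$.

A \emph{chain} for a tower over $K$ is a sequence of elementary maps $f_0,\dots,f_m\colon B_0\to\mathbb U$ over $K$ such that
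\[f_{i+1}\restriction B_1=f_i\circ\sigma\quad\text{and}\quad f_iB_0\ind{f_i\sigma B_1}\bigcup_{l>i}f_lB_0\qquad(i<m).\]
Chains exist: choose the maps from right to left.

\begin{proposition}\label{P:terms}
Let $\nu$ be infinite. Consider a tower of height $n$ over $K$ in which $B_1,\dots,B_n$ are $\aleph_1$-saturated and $\tp(B_j/K)$ is internally $\beth_j(\nu)$-large for $j<n$. Let $b\in B_0$ and $r(w)\in S(K)$. Let $\varphi$ be an $\mathcal L(K)$-formula such that $\varphi(f_0b,\dots,f_mb,e)$ holds for every chain and every $e\models r$ independent of its images over $K$.

Then there are $p_1,\dots,p_n\in S(K)$, with $p_k$ internally $\beth_{k-1}(\nu)$-large, and a term $t$ in the variables $z_{k,i}$, $i<k\leq n$, such that $\varphi(t^{[0]},\dots,t^{[m]},w)$ is forced when $w$ is assigned $r$.
\end{proposition}
\begin{proof}
We use induction on $n$. If $n=1$, chains are Morley sequences over $K$; take $p_1=\tp(b/K)$ and $t=z_{1,0}$. Let $n>1$, $B^-=B_1$ and $B^+=\sigma B_1$.

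Define $\mathcal L(K)$-formulas $\varphi_i(y_i,x_i,\dots,x_m,w)$ and tuples $c_i\in B^-$, for $i\leq m+1$, as follows. Start with $\varphi_0=\varphi$ and $c_0$ empty. Let $\varphi_{i+1}(\sigma c_{i+1},x_{i+1},\dots,x_m,w)$ be the $\varphi_i$-definition of $\tp(c_ib/B^+)$. For a chain and $e$ as in the statement, with $f_{m+1}=f_m\sigma$, induction on $i$ shows that $\varphi_i(f_ic_i,f_ib,\dots,f_mb,e)$ holds. In particular,
\begin{equation}\label{e:last}
\varphi_{m+1}(y_{m+1},w)\in\tp(c_{m+1}/K)\otimes r.
\end{equation}

Apply Lemma \ref{L:step} to $b$, $c=(c_0,\dots,c_m)$ and a formula coding $\varphi_0,\dots,\varphi_m$. We get $D$, $I$ and $b'$. The sets $D\supseteq\sigma B_2\supseteq\dots\supseteq\sigma B_n$, with the map $\sigma\restriction\sigma B_2$, form a tower of height $n-1$. By Lemma \ref{L:step}(3), it satisfies our hypotheses with $2^\nu$ in place of $\nu$. Also, $\tp(I/K)$ is internally $\nu$-large by Lemma \ref{L:closure}.

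Let $f'_0,\dots,f'_{m+1}$ be a chain for the shorter tower, and put $D_i=f_i'D$ and $C_i=f'_iB^+$. Take copies $I_0,\dots,I_m$ of $I$ over $K$ and $e\models r$, independent over $K$ of each other and of $\bigcup_iD_i$. By stationarity, the type of this whole configuration over $K$ is uniquely determined. Since $B^-\ind{\sigma B_2}D$, stationarity also shows that for $i\leq m$ there is an elementary map
\[h_i\colon B^-DI\longrightarrow Z_i:=C_iD_{i+1}I_i\]
that equals $f'_i\sigma$ on $B^-$, equals $f'_{i+1}$ on $D$, and sends $I$ to $I_i$. Let $b_i$ be an \emph{arbitrary} realization of $h_i(\tp(b'/B^-DI))$.

\begin{claim}
For all $l\leq m+1$,
\[D_{\leq l}I_{<l}b_{<l}\ind{C_l}D_{>l}I_{\geq l}b_{\geq l}\,e.\]
\end{claim}
\begin{proof}
With the $b_i$ omitted, this follows from the definition of a chain and the choice of the $I_i$ and $e$. We insert $b_0,\dots,b_m$ in turn. Suppose that all the statements hold with $b_{\geq i}$ omitted. Those for $l=i$ and $l=i+1$, whose bases are models contained in $Z_i$, give
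\[Z_i\TV D_{\leq i+1}I_{\leq i}b_{<i}\TV D_{\leq m+1}I_{\leq m}b_{<i}\,e.\]
By Lemma \ref{L:isolation}(1), $b_i$ is independent of the last set over $Z_i$. For $l>i$ the set $Z_i$ lies in the left side of the statement. For $l\leq i$ it lies in the union of the base and the right side. By transitivity, $b_i$ can be added to the corresponding side.
\end{proof}

In particular $b_iC_i\ind{C_{i+1}}b_{>i}e$. So Lemma \ref{L:step}(2) gives
\[\varphi_i(f'_i\sigma c_i,b_i,\dots,b_m,e)\iff\varphi_{i+1}(f'_{i+1}\sigma c_{i+1},b_{i+1},\dots,b_m,e).\]
Together with \eqref{e:last}, this proves $\varphi(b_0,\dots,b_m,e)$.

The $b_i$ were arbitrary. By compactness there is $\theta(x,u,d,g)\in\tp(b'/B^-DI)$, with $u\in B^-$, $d\in D$ and $g\in I$, such that the formulas $\theta_i(x)=\theta(x,f'_i\sigma u,f'_{i+1}d,h_ig)$ satisfy
\[\bigwedge_{i\leq m}\exists x\,\theta_i(x)\ \wedge\ \forall x_0\dots x_m\Bigl(\bigwedge_{i\leq m}\theta_i(x_i)\to\varphi(x_0,\dots,x_m,e)\Bigr).\]
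This is a formula in the images of $(\sigma u,d)\in D$ under the chain $(f'_i)$ and in the tuple $(h_0g,\dots,h_mg,e)$, which is independent of that chain. Apply the induction hypothesis to it, using the variables $z_{1,0},\dots,z_{1,m},w$ for the latter tuple, with $p_1=\tp(g/K)$. Raise by one the index $k$ of the resulting types and of their variables. We get types $p_2,\dots,p_n$, and a term $(t_1,t_2)$ in the variables $z_{k,i}$, $i<k-1$, that takes the place of $(\sigma u,d)$. Then $t=F_\theta(t_1,t_2^{[1]},z_{1,0})$ is as required.
\end{proof}

\begin{definition}
A \emph{scheme} consists of a finite set $S$ of positive integers, internally $\beth_{k-1}(\mu)$-large types $p_k\in S(K)$ for $k\in S$, and a term $t$ in the variables $z_{k,i}$, $i<k\in S$, such that $E(t,t^{[1]})$ is forced.
\end{definition}

Since $E$ is irreflexive, $S\neq\emptyset$ in every scheme.

\begin{corollary}\label{C:scheme}
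There is a scheme.
\end{corollary}
\begin{proof}
Let $f_0,f_1$ be a chain for the ultrapower tower. By \eqref{e:edge} and independence, $E(f_0a,f_1a)$ is equivalent to $\delta(f_1a,f_0\sigma c)$. This holds because $f_0\sigma c=f_1c$. Apply Proposition \ref{P:terms}.
\end{proof}

\section{Canonical terms}\label{S:canonical}
Given a scheme, let $\Omega=S\times\omega$, ordered lexicographically. The \emph{shape} of a finite $u\subseteq\Omega$ is the function $k\mapsto|u_k|$, where $u_k=\{i:(k,i)\in u\}$. Call $u$ \emph{full} if $|u_k|=k$ for all $k\in S$. For full $u$, let $t(z_u)$ be the result of substituting the variables indexed by $u$ into $t$, in increasing order.

\begin{lemma}\label{L:canonical}
In any scheme the term can be changed so that, for all full $v,w$, each of the formulas $E(t(z_v),t(z_w))$ and $t(z_v)=t(z_w)$ is forced or has a forced negation.
\end{lemma}
\begin{proof}
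Let $g_{k,i}\models p_k$, for $(k,i)\in\Omega$, be independent over $K$. We build enumerated models $A_u$ for finite $u\subseteq\Omega$, with $A_\emptyset=K$. For $u\neq\emptyset$, the model $A_u$ will contain and be locally atomic over
\[A_u^-=\{g_j:j\in u\}\cup\bigcup_{v\subsetneq u}A_v,\]
and the type of $((g_j)_{j\in u},(A_v)_{v\subseteq u})$ over $K$ will be a type $r_s$ depending only on the shape $s$ of $u$. Call any family with these properties, indexed by a downward closed collection $\mathcal J$, a \emph{system}.

\begin{claim}
The type of a system over $K$ is determined by $\mathcal J$ and the $r_s$. Moreover, suppose that a formula holds of finitely many $g_j$ and of tuples $b_u\in A_u$, and let $i\in\Omega$. Then it still holds after replacing $g_i$ by a suitable tuple from $K$, and each $b_u$ with $i\in u$ by a suitable tuple from $A_{u\setminus\{i\}}$.
\end{claim}
\begin{proof}
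We may assume that $\mathcal J$ is finite and use induction on $|\mathcal J|$. For $\mathcal J=\{\emptyset\}$, use stationarity and finite satisfiability. Otherwise let $v\in\mathcal J$ be maximal, and let $A'$ consist of all the $g_j$ and all the $A_u$ with $u\neq v$. Applying the second assertion for $\mathcal J\setminus\{v\}$ to the relevant indices $i\notin v$ in turn, we get $A_v^-\TV A'$. By Lemma \ref{L:isolation}(1), $\tp(A_v/A')$ is determined.

For the second assertion write the formula as $\varphi(b_v,b)$ with $b\in A'$. Take $\theta(x)\in\tp(b_v/A_v^-)$ implying $\varphi(x,b)$, and apply the induction hypothesis to
\[\exists x\,\theta(x)\wedge\forall x\,(\theta(x)\to\varphi(x,b)).\]
If $i\notin v$, the parameters of $\theta$ do not move and we keep $b_v$. If $i\in v$, they move into the model $A_{v\setminus\{i\}}$, and we replace $b_v$ by a solution there.
\end{proof}

By the claim, the type of $A_u^-$ is determined by the choices for smaller shapes. So we can choose the $r_s$ by induction, using Fact \ref{F:models}(1), and get a system on all finite subsets of $\Omega$. Its union $A$ is a model. The claim, applied to equality, gives $A_u\cap A_v=A_{u\cap v}$. Hence each tuple $b\in A$ lies in $A_u$ for a least $u$.

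Choose Skolem functions on $A$ with $F_\theta(b)\in A_u$ for this least $u$. Do so for one $u$ of each shape, and transport the choices along the enumerations. Then $A\models T^{sk}$, and for full $v$ the element $t(g_v)$ occupies a position in $A_v$ that does not depend on $v$. The edge forced by the scheme holds in $A$.

Let $\Gamma$ be the complete $\mathcal L(K)$-type of the system, with variables $z_j$ for $g_j$ and $x_u$ for $A_u$, $u\neq\emptyset$. We claim that any finite $\Gamma_0\subseteq\Gamma$ becomes forced when the entries of each $x_u$ are replaced by suitable terms in $z_u$, depending only on the position and the shape of $u$. Use induction on the largest size $l$ of a set $u$ with $x_u$ occurring in $\Gamma_0$. If none occurs, there is nothing to prove. Otherwise, by the uniqueness of systems and compactness, $\Gamma_0$ follows from finitely many formulas of $\Gamma$ involving only smaller sets, together with finitely many formulas
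\[\theta_s(x_u,z_u,(x_v)_{v\subsetneq u}),\qquad|u|=l,\]
with one $\theta_s\in r_s$ for each shape $s$. Add the formulas $\exists x_u\,\theta_s$ to the former and apply the induction hypothesis. Then use $F_{\theta_s}$ for the relevant entries of $x_u$.

Up to renaming there are finitely many pairs of full sets $v,w$. Let $\Gamma_0$ record, for each of them, whether $t(g_v)$ and $t(g_w)$ are adjacent and whether they are equal. The term assigned to the position of $t(g_v)$ is as required.
\end{proof}

\begin{proposition}\label{P:minimal}
There is a scheme as in Lemma \ref{L:canonical} such that, for all full $v,w$:
\begin{enumerate}
\item if $E(t(z_v),t(z_w))$ is forced, then for each $k\in S$ either $v_k\to^+w_k$ or $v_k\to^-w_k$;
\item if $v\neq w$, then $t(z_v)\neq t(z_w)$ is forced.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose a scheme minimizing $\sum_{k\in S}2^k$ and apply Lemma \ref{L:canonical}. Consider two substitutions $v,w$ for the variables of $t$, where $v_k,w_k$ are injective $k$-tuples, not necessarily increasing. Let $\pi_k$ be the partial map on $\{0,\dots,k-1\}$ with $\pi_k(i)=i'$ if $v_k(i)=w_k(i')$.

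\begin{claim}
If $E(t(z_v),t(z_w))$ is forced and all the $\pi_k$ are increasing, then each $\pi_k$ is the map $i\mapsto i-1$ on $\{1,\dots,k-1\}$ or its inverse.
\end{claim}
\begin{proof}
The map $\pi_k$ splits $\{0,\dots,k-1\}$ into fixed points and maximal paths $i_{l-1}\mapsto\dots\mapsto i_0$ with $1\leq l\leq k$. At the positions $i_0,\dots,i_{l-1}$ of a path, $z_v$ has variables $y_0,\dots,y_{l-1}$ and $z_w$ has $y_1,\dots,y_l$. Different paths and fixed points involve disjoint variables.

The edge follows from $T^{sk}$ and one formula of the product type. By finite satisfiability, it remains forced after the variables at the fixed points are replaced by suitable constants from $K$. Let $S'$ be the set of sizes of paths. For $l\in S'$ merge all paths of size $l$, and let $p'_l$ be the product of their types. Since $l\leq k$ for every path of $\pi_k$, Lemma \ref{L:closure} shows that $p'_l$ is internally $\beth_{l-1}(\mu)$-large. We have obtained a scheme on $S'$.

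Suppose that some $\pi_k$ is not a single path through all $k$ positions, and take the largest such $k$. Then $S'$ agrees with $S$ above $k$ and omits $k$, contrary to minimality. Finally, the paths of an increasing map are monotone.
\end{proof}

This gives (1). If (2) fails, then $t(z_v)=t(z_w)$ is forced, and the variable at some position $(k,i)$ of $z_v$ does not occur in $z_w$. Renaming that variable, we see that putting a new variable at position $(k,i)$ is forced to leave the value of $t$ unchanged. Put the same new variable at this position on both sides of $E(t,t^{[1]})$. The resulting edge is forced and its maps are increasing, but $\pi_k$ fixes $i$. This contradicts the claim.
\end{proof}

\section{Conclusion: stable graphs}\label{S:conclusion}
It remains to realize a scheme inside $G$.

\begin{theorem}\label{T:main}
Let $G$ be a stable graph and $\mu$ an infinite cardinal. Then $\chi(G)>\mu$ if and only if $G$ contains an induced copy of a $\mu$-shift product.
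\end{theorem}
\begin{proof}
One direction is Lemma \ref{L:easy}. Assume that $\chi(G)>\mu$ and take the scheme of Proposition \ref{P:minimal}. List the variables $z_{k,i}$ with $k\in S$ and $i<2k$ lexicographically as $y_1,\dots,y_N$, and let $p_{k(l)}$ be the type of $y_l$. There are finitely many forced statements about adjacency and equality of terms $t(z_v),t(z_w)$ in these variables. By compactness they follow from the Skolem axioms and a single formula $\eta_N(y_1,\dots,y_N)$ of the product type.

By downward induction let $\eta_{l-1}(y_1,\dots,y_{l-1})$ be the $p_{k(l)}$-definition of $\eta_l$. Then $\eta_0$ is true. Let $e=(e_i)/\mathcal D\in K$ list the parameters of $t$ and of all the $\eta_l$. We claim that for almost all $i$, after replacing $e$ by $e_i$, the sentence $\eta_0$ holds in $M$ and:
\begin{itemize}
\item[$(*)$] for each $k\in S$ and $A\subseteq M$ with $|A|\leq\beth_{k-1}(\mu)$, there is $g\in M$ such that $\eta_{l-1}(a)\to\eta_l(a,g)$ for all $a\in A$ and all $l$ with $k(l)=k$.
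\end{itemize}
Indeed, otherwise the ultraproduct of counterexamples for one fixed $k$ would contradict the internal largeness of $p_k$. Fix such an $i$.

Choose $g_{k,\alpha}\in M$, for $k\in S$ and $\alpha<\lambda_k$, by recursion in lexicographic order, applying $(*)$ to the set of all earlier entries. At stage $(k,\alpha)$ this set has size at most $\beth_{k-1}(\mu)$. Then $\eta_N$ holds for every increasing choice of $2k$ indices from each $\lambda_k$.

Expand $M$ by arbitrary Skolem functions and map $v\in V_S$ to the vertex $t(g_v)$ of $G$. Any two members of $V_S$ use at most $2k$ indices from $\lambda_k$. So adjacency and equality of their images are exactly as forced, and depend only on the pattern of equalities among their entries. By Proposition \ref{P:minimal}, the map is injective, and each pattern that gives an edge is of the form $(v_k\to^{\varepsilon(k)}w_k)_{k\in S}$. The set $\Sigma$ of these $\varepsilon$ contains the constant $+$ and is closed under reversing all signs. The image is the $\mu$-shift product given by $S$ and $\Sigma$.
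\end{proof}

\begin{corollary}\label{C:main}
Let $G$ be a stable graph with $\chi(G)>\mu\geq\aleph_0$.
\begin{enumerate}
\item $G$ contains an induced copy of $\Sh_n(\mu^+)$ for some $n\geq1$. If $|G|\leq\beth_k(\mu)$, one can take $n\leq k$.
\item Some induced subgraph of $G$ of size less than $\beth_\omega(\mu)$ has chromatic number greater than $\mu$.
\item If $H$ is also stable and $\chi(H)>\mu$, then $\chi(G\times H)>\mu$.
\end{enumerate}
\end{corollary}
\begin{proof}
Take an induced $\mu$-shift product in $G$ and let $n=\max S$. Its size is $\beth_{n-1}(\mu)^+$, and $v\mapsto(v\restriction k)_{k\in S}$ embeds $\Sh_n(\mu^+)$ into it as an induced subgraph. This proves (1) and (2). For (3), Lemma \ref{L:easy} shows that $X_m(\mu)$ maps to both $G$ and $H$ for large $m$.
\end{proof}

For general graphs (3) is false \cite{Hajnal}. We end by showing that neither the products nor the stability can be dropped from Theorem \ref{T:main}.

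\begin{example}\label{E:products}
For every infinite $\mu$ there is an $\omega$-stable graph $G$ with $\chi(G)>\mu$ that receives no homomorphism from any $\Sh_n(\lambda)$ of chromatic number greater than $\mu$.

Let $H_k$ be defined like $\Sh_k(\lambda_k)$, but on all injective $k$-tuples. It has no closed walk of odd length less than $k$, since some entry would survive the walk and end at a different position. The graph $G=H_4\times H_{12}$ is definable in a pair of pure sets, so it is $\omega$-stable. It contains a $\mu$-shift product with $S=\{4,12\}$, so $\chi(G)>\mu$.

Suppose that $\Sh_n(\lambda)$ maps to $G$, with $\lambda$ an infinite cardinal. The vertices $(0,\dots,n-1)$ and $(n+1,\dots,2n)$ are joined by walks of lengths $n$ and $n+1$. Hence $2n+1\geq12$, that is, $n\geq6$. Let $k=\lceil n/3\rceil$, and send $(\alpha_0,\dots,\alpha_{k-1})$ to the first $n$ entries of
\[(3\alpha_0,3\alpha_0+1,3\alpha_0+2,3\alpha_1,\dots).\]
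This takes edges of $\Sh_k(\lambda)$ to pairs joined by a walk of length $3$. As $H_4$ has no triangles, composing with the map to $H_4$ gives a coloring of $\Sh_k(\lambda)$ with at most $\beth_4(\mu)$ colors. By Fact \ref{F:arc}, $\lambda\leq\beth_{k+3}(\mu)\leq\beth_{n-1}(\mu)$, and so $\chi(\Sh_n(\lambda))\leq\mu$.
\end{example}

\begin{theorem}\label{T:converse}
Let $\mu$ be infinite and let $T$ be a complete theory with $|T|\leq2^\mu$. Then $T$ is stable if and only if every graph of chromatic number greater than $\mu$ definable in a model of $T$ contains an induced $\mu$-shift product.
\end{theorem}
\begin{proof}
A graph definable in a stable structure is stable, so one direction follows from Theorem \ref{T:main}. Suppose that $T$ is unstable. Then some definable asymmetric relation $\lhd$ on tuples has an infinite chain. Put $\kappa=2^\mu$ and let $\theta$ be the least cardinal with $2^\theta>\kappa$, so that $2^{<\theta}\leq\kappa$. Take $J\subseteq\{0,1\}^\theta$ of size $\kappa^+$, ordered lexicographically. Let $N\models T$ be the Skolem hull of a $\lhd$-increasing sequence indexed by $J$ that is indiscernible in a Skolem expansion of $T$. Then $|N|=\kappa^+$.

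\begin{claim}
$N$ has no increasing and no decreasing $\lhd$-chain of length $\kappa^+$.
\end{claim}
\begin{proof}
Suppose that $(a_i)_{i<\kappa^+}$ is one. Thinning out, we may assume that the $a_i$ are the values of one term at increasing tuples $\eta_i$ from $J$. By the $\Delta$-system lemma, we may also assume that two of these tuples share entries only in coordinates that are constant along the sequence. Discard each $i$ for which, for some $\xi<\theta$, at most $\kappa$ indices $i'$ satisfy $\eta_{i'}\restriction\xi=\eta_i\restriction\xi$ entrywise. At most $\kappa$ indices are discarded.

Take $i<j$ among the rest, and $\xi<\theta$ so large that distinct entries of $\eta_i\eta_j$ differ below $\xi$. Choose $i'>j$ with $\eta_{i'}\restriction\xi=\eta_i\restriction\xi$. Then $\eta_{i'}\eta_j$ and $\eta_i\eta_j$ have the same order type. So $a_{i'}a_j$ and $a_ia_j$ have the same type, which contradicts asymmetry.
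\end{proof}

Let $G$ be the underlying graph of $\Arc(\lhd)$. By Fact \ref{F:arc}, $\chi(G)>\mu$. Suppose that $G$ contains an induced $\mu$-shift product. As $|G|=\kappa^+$, we have $S\subseteq\{1,2\}$.

If $1\in S$, varying the coordinate in $[\lambda_1]^1$ gives vertices $x_i,y_i$, $i<\omega$, such that $x_i$ is adjacent to $y_j$ exactly when $i\neq j$. By Ramsey's theorem and symmetry, we may assume that the head of $x_i$ is the tail of $y_j$ whenever $i<j$. The pairs $(1,2)$, $(0,2)$ and $(0,1)$ then show that $x_1$ is adjacent to $y_1$, a contradiction.

So there is an embedding $h$ of $\Sh_2(\kappa^+)$ into $G$. For $\omega\leq\beta<\kappa^+$, consider the infinite families of arcs $\{h(\alpha,\beta):\alpha<\beta\}$ and $\{h(\beta,\gamma):\gamma>\beta\}$. Each arc of the first shares exactly one endpoint with each arc of the second. Some point $a_\beta$ lies on infinitely many arcs of the second family, hence on all arcs of the first, hence on all arcs of the second. By adjacency, it is the head of all arcs of one family and the tail of all arcs of the other. Take $\kappa^+$ many $\beta$ with the same alternative. For $\beta<\gamma$ among them, $h(\beta,\gamma)$ is always $(a_\beta,a_\gamma)$ or always $(a_\gamma,a_\beta)$. This contradicts the claim.
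\end{proof}

The edge relation in this last proof is a disjunction of two equalities, so it is stable. Thus, in contrast with the clique theorem of \cite{HKS3}, Theorem \ref{T:main} fails if only the edge relation is assumed to be stable.

\end{document}
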